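\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}

\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\A{{\cal A}}
\def\CC{{\cal C}}
\def\DD{{\cal D}}
\def\W{{\cal W}}
\def\eps{\varepsilon}
\def\Vol{{\rm Vol}}

\begin{document}
\title{Random Subspaces, Hashing and the Gromov Width of Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\it {\bf Abstract:} We use methods of Asymptotic Geometric Analysis to construct non-linear symplectic embeddings of balls. As a result, all normalized symplectic capacities of an arbitrary convex body in $\R^{2n}$ agree up to a factor $n^{5/11+o(1)}$.}

\section{Short Introduction}

How far apart can two symplectic capacities of the same convex body be? Let $\beta_n$ be the least number such that
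\[ c^Z(K)\le \beta_n\, c_B(K) \]
for every convex body $K\subset\R^{2n}$, where $c_B$ is the Gromov width and $c^Z$ is the cylindrical capacity (see Section~\ref{sec2}). Viterbo \cite{V} proved that $\beta_n\le 4n^2$, and this is the best general estimate we have found in the literature. It is a well known question whether $\beta_n$ is bounded. We do not answer it in full. We prove that $\beta_n\le n^{5/11+o(1)}$. In particular $\beta_n=o(\sqrt n)$, a bound which linear embeddings cannot give even for centrally symmetric bodies.

The idea is to cut a ball into pieces, each of which fits into a translate of $K$, and then to translate the pieces. The cutting is done by action variables of a few random subspaces, into which a Hamiltonian flow writes information about the other coordinates. Such a flow necessarily moves these coordinates, and the main point is to make it move them only in directions which are cheap for $K$.

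\noindent{\bf Notations:} We identify $\R^{2n}$ with ${\mathbb C}^n$. We write $J$ for multiplication by $i$, $B$ for the closed unit ball, $G$ for a standard Gaussian vector and $\eps_j$ for independent random signs. The gauge, support function and polar of a convex set $T$ are $\|\cdot\|_T$, $h_T$ and $T^\circ$, and the nearest point map is $\pi_T$. We put $w(T)=\E h_T(G)$ and $T^\omega=JT^\circ$.

A number $0<\eps<10^{-3}$ is fixed, $n$ is large, and $\delta=n^{-1/2}$. The letters $C,c$ denote positive constants depending at most on $\eps$, and $\Lambda$ denotes a quantity of the form $C(\log n)^C$. All three may change from line to line. We write $s\lesssim t$ for $s\le\Lambda t$. A quantity is {\it negligible} if it is $O(n^{-m})$ for every $m$, uniformly in $K$.

\noindent{\bf Structure of the paper:} Section~\ref{sec2} contains the symplectic background and the statement of the theorem. Section~\ref{sec3} prepares the convex geometric and probabilistic tools, and the embedding is constructed in Section~\ref{sec4}.

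\section{Symplectic background and the main theorem}\label{sec2}

\begin{definition}
The Gromov width $c_B(U)$ of $U\subset\R^{2n}$ is the supremum of $\pi r^2$ over the balls of radius $r$ which embed symplectically into $U$. The cylindrical capacity $c^Z(U)$ is the infimum of $\pi r^2$ over the cylinders $B^2(r)\times{\mathbb C}^{n-1}$ into which $U$ embeds symplectically. Allowing only linear maps in the last definition gives $c^Z_{lin}(U)$.
\end{definition}

Every normalized symplectic capacity lies between $c_B$ and $c^Z$. It was long conjectured that the two coincide on convex bodies, until Haim-Kislev and Ostrover \cite{HO} found a counterexample. The asymptotic version of the conjecture (see \cite[Question 1.3]{GO} and the references there) is not affected by their example.

\begin{question}
Is $\sup_n\beta_n$ finite?
\end{question}

Gluskin and Ostrover \cite{GO} showed that for centrally symmetric bodies $c^Z$ is at most four times the Ekeland--Hofer--Zehnder capacity. They also found a rotated cube whose Gromov width exceeds the capacity of every linearly embedded ball by a factor of order $\sqrt n$. For Lagrangian products there is the following recent result, from which Tang and Zhang \cite{TZ} deduced that all normalized capacities agree on symmetric Lagrangian products.

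\begin{theorem}[\cite{OA}]\label{polar}
If $T\subset\R^n$, $n\ge2$, is an origin-symmetric convex body, then the interior of $T\times T^\circ$ has Gromov width $4$.
\end{theorem}

Our result requires neither symmetry nor a product structure.

\begin{theorem}\label{main}
For every $\eps>0$ there is a constant $C_\eps$ such that for every $n$ and every convex body $K\subset\R^{2n}$,
\[ c^Z(K)\le C_\eps\, n^{5/11+\eps}\, c_B(K). \]
\end{theorem}

Let $D=K-K$ and $E=D^\omega$. From now on we rescale $K$ so that the maximum of $\omega$ on $D^\circ\times D^\circ$ is $1$. Then
\begin{equation}\label{norm}
E\subset D,\qquad c^Z(K)\le \pi/2 .
\end{equation}
Indeed, an extremal pair of functionals is a pair of conjugate coordinates, each varying on $K$ by at most $1$.

The construction starts from a ball inside a multiple of $D$. This ball is supplied by the following consequence of Theorem~\ref{polar}.

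\begin{lemma}\label{sym}
If $Q=-Q$ is a convex body in $\R^{2n}$, $n\ge2$, and $Q^\omega\subset Q$, then $c_B(Q)\ge c$.
\end{lemma}

\noindent{\bf Proof.} Take a maximal symmetric convex set $Q_0\supset Q^\omega$ on which $|\omega|\le1$. Then $Q_0=Q_0^\omega\subset Q$. Write $x=(q,p)$, let $\|\cdot\|$ be the gauge of $Q_0$, and let $T$ be the projection of $Q_0$ to the $q$-space. The section of $Q_0$ by $\{q=0\}$ is $T^\circ$. Let $S$ be the square of a smooth norm lying between $\|\cdot\|$ and $2\|\cdot\|$. By self-polarity $\|J\nabla S(x)\|\le8\|x\|$. Consider the locally Lipschitz function
\[ f(q)=\max_p\big(\langle p,q\rangle/2-S(q,p)\big). \]
Let $q\in T$, let $x$ be a maximizer, and let $x_0\in Q_0$ lie over $q$. Then $S(x)-S(x_0)\le|\omega(x,x_0)|/2\le\|x\|/2$, so $\|x\|\le3$. If $f$ is differentiable at $q$, then
\[ (q,\nabla f(q))=x/2+(\partial_pS(x),-\partial_qS(x))\in26\,Q_0 . \]
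After convolving $f$ with an even mollifier, the graph of $\nabla f$ over $T/2$ still lies in $26\,Q_0$. The shear $(q,p)\mapsto(q,p+\nabla f(q))$ thus maps $(T/2)\times T^\circ$ into $27\,Q_0$, and Theorem~\ref{polar} applies. $\hfill\square$

\section{Tools from asymptotic geometric analysis}\label{sec3}

We begin with a symplectic position in which $K$ contains most of a Gaussian measure. It rests on two known theorems.

\begin{theorem}[Artstein-Avidan, Milman, Ostrover \cite{AMO}]\label{amo}
A symmetric convex body $T\subset\R^{2j}$ satisfies $c^Z_{lin}(T)\le C\,(\Vol (T)/\Vol (B^{2j}))^{1/j}$, with $C$ universal.
\end{theorem}

\begin{theorem}[Bizeul, Klartag \cite{BK}]\label{bk}
If $Z$ is an isotropic log-concave random vector in $\R^d$, $d\ge2$, then $\E\|G\|\le C\log d\cdot\E\|Z\|$ for every gauge $\|\cdot\|$, with $C$ universal.
\end{theorem}

\begin{lemma}\label{pos}
After an affine symplectic map, $0\in{\rm int}\,K$ and there is a complex diagonal matrix $M$ with entries $M_1\ge\dots\ge M_n\ge1$ such that
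\[ \E\|MG\|_{K\cap-K}\lesssim\sqrt n,\qquad K\subset n^2MB . \]
\end{lemma}

\noindent{\bf Proof.} Put the origin at the centroid, so that $-K\subset2nK$. The formula $\ell(u)=\inf_y\E\|uG+y\|_K$ defines a norm on $2n\times2n$ matrices, which depends only on $uu^T$.

Suppose that $uu^T$ is the covariance of a log-concave measure on $K$, with barycenter $z$. Then $\ell(u)\lesssim1$. Indeed, by Theorem~\ref{bk} and Gaussian concentration, $\xi=(\|uG\|_{K-z}-\Lambda)_+$ has mean at most $1/n$ for a suitable $\Lambda$, and $\|uG+\Lambda z\|_K\le\Lambda+(2n+1)\xi$.

Next we use a weighted version of Lewis' argument \cite{Le}. Let $p=\lceil\log n\rceil$, and minimize $\Phi(u)=\frac12{\rm tr}(A^TA)^p$, where $A=u^{-1}Ju^{-T}$, over $\{\ell\le1\}$. By Williamson's normal form we may assume, after a linear symplectic map, that the minimizer $u$ is complex diagonal with entries $0<d_1\le\dots\le d_n$. Then $\Phi=\sum d_j^{-4p}$. Differentiating towards $u'O$, with $O$ orthogonal, gives the trace norm bound
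\begin{equation}\label{lewis}
\|u^{-4p-1}u'\|_{S_1}\le2\Phi\,\ell(u')\qquad\mbox{for all }u' .
\end{equation}
Choose $j$ with $jd_j^{-4p}\ge\Phi/(1+\log n)$. Let $\Pi$ be the projection to the first $j$ complex coordinates, and let $T=\Pi K$. By (\ref{norm}), $|\omega|\le1$ on $(\Pi D)^\circ$, so $c^Z_{lin}(\Pi D)\ge\pi$. Theorem~\ref{amo} and the Rogers--Shephard inequality give $\Vol(T)\ge c^j\Vol(B^{2j})$.

Following Klartag \cite{Kl}, consider the probability measures proportional to $e^{\langle\xi,x\rangle}dx$ on $K$, for $\xi\in{\mathbb C}^j$. Let $y(\xi)$ be the projection of the barycenter. Then $y$ is a diffeomorphism onto ${\rm int}\,T$, and its differential is the projected covariance. The divergence theorem gives $h_T(\xi)-\langle\xi,y(\xi)\rangle\le2n$. Hence, if $z$ is the Santal\'o point of $T$, the image of $4n(T-z)^\circ$ contains $(T+z)/2$. By Santal\'o's inequality, $\det dy\ge(c/n)^{2j}$ at some point.

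Let $u'$ be the square root of the covariance at that point. Then (\ref{lewis}) yields $jd_j^{-4p-1}\delta\lesssim\Phi$, and so $\delta\lesssim d_j$. By the choice of $p$, also $d_1\ge\Phi^{-1/4p}\ge cd_j$.

Finally, bring $\Sigma=uu^T+{\rm Cov}(K)$ to Williamson form. The entries of $\Sigma^{1/2}$ are at least $d_1$, we have $\ell(\Sigma^{1/2})\lesssim1$, and $D\subset Cn\Sigma^{1/2}B$. By Markov's inequality there is $z\in{\rm int}\,K$ such that, with probability at least $1/2$, both $\pm\Sigma^{1/2}G$ lie in $\Lambda(K-z)$. Move the origin to $z$, and let $M=\Lambda\sqrt n\,\Sigma^{1/2}$ with the coordinates reordered. $\hfill\square$

\medskip
We keep this position and set $N=K\cap(-K)\cap B$. Then
\begin{equation}\label{flat}
N\subset D,\qquad w(E)\le w(N^\circ)\lesssim\sqrt n,\qquad \delta B\subset\Lambda N,\qquad \delta MB\subset\Lambda K .
\end{equation}

\begin{lemma}\label{sub}
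Given at most $C$ positive integers with sum at most $n^{0.9}$, there are mutually orthogonal complex subspaces of these dimensions with the following properties. Let $F$ be the sum of some of them, $k=\dim_{\mathbb C}F$, and $P$ the orthogonal projection onto $F$. Then:
\begin{enumerate}
\item[(a)] $\E\|PG\|_N\lesssim\sqrt k$ and $B\cap F\subset\Lambda(N+\sqrt{k/n}\,B)$.
\item[(b)] $PE\subset\Lambda\sqrt k\,D$.
\item[(c)] If $0<a\le k^{-1/2}$, there is a linear symplectic map $S_F$ of $F$ with $\|S_F^{\pm1}\|\lesssim1+\sqrt{ak}$ and $\|S_Fy\|_D\lesssim|y|/\sqrt a$.
\item[(d)] If $f_1,\dots,f_s\in N^\circ$ and $\sum_j|\langle f_j,x\rangle|\le W\|x\|_D$ for all $x$, then
\[ \E\Big\|PJ\sum\eps_jf_j\Big\|_D\lesssim\sqrt{sk}+Wk/\sqrt n . \]
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} If ${\cal E}$ is the John ellipsoid of $D$, then $(2n)^{-1/2}{\cal E}^\omega\subset E\subset D$. Adding these two ellipsoids in Williamson coordinates, we see that $2D$ contains a linear symplectic image of $(2n)^{-1/4}B$. In suitable unitary coordinates $(q_j,p_j)$ its semi-axes are $(2n)^{-1/4}\mu_j^{\pm1}$, with $\mu_j\ge1$.

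Choose $\mu\in[1,n^{1/4}]$ and at least $cn/\log n$ indices for which $\min(\mu_j,n^{1/4})$ is within a factor $2$ of $\mu$. Let $f_q,f_p$ be the projections of a vector $f$ to the corresponding $q$-axes and $p$-axes. Put $m_q=n^{1/4}/\mu$ and $m_p=n^{1/4}\mu$. Using also $\delta B\subset\Lambda D$, we get $|f_*|\lesssim m_*h_D(f)$ for $*=q,p$.

Take the complexifications of mutually orthogonal subspaces of the chosen $q$-space, rotated together at random. Put $\kappa=\sqrt{k/n}$. Recall that a random rank $k$ projection of a set $T\subset rB^d$ has expected radius at most $C(r\sqrt k+w(T))/\sqrt d$. Apply this to $\{f_*:f\in N^\circ,\ |f_*|\le r\}$ for dyadic $r\in[1,n]$. By (\ref{flat}) and Markov's inequality there is a rotation such that, for all $F$, the first claim of (a) holds and
\begin{equation}\label{proj}
|Pf_*|\lesssim\kappa|f_*|+h_N(f)\lesssim\sqrt k\,h_N(f).
\end{equation}
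The second claim of (a) is the dual form of this.

Put $b_*=1+\kappa m_*$. Then $b_q\le b_p\le b_pb_q\le C\sqrt k$ and $|Pf_*|\lesssim b_*h_D(f)$. Hence $\|y\|_D\lesssim b_q|y_q|+b_p|y_p|$ on $F$. In particular
\[ \|PJf\|_D\lesssim b_q|Pf_p|+b_p|Pf_q| , \]
which gives (b). For (c) take $S_F(y_q,y_p)=(\nu y_q,y_p/\nu)$ with $\nu=\max(1,\sqrt a\,b_p)$.

In (d) all the sums $\sum\pm f_j$ lie in $WD^\circ$, so $\sum|(f_j)_*|^2\lesssim W^2m_*^2$. By (\ref{proj}), the number $\sigma_*=(\sum|P(f_j)_*|^2)^{1/2}$ satisfies both $\sigma_*\lesssim\sqrt{sk}$ and $\sigma_*\lesssim\kappa Wm_*+\sqrt s$. Since $m_pm_q=\sqrt n$ and $\kappa m_*\le\sqrt k$, we obtain $b_q\sigma_p+b_p\sigma_q\lesssim\sqrt{sk}+\kappa^2W\sqrt n$. $\hfill\square$

\medskip
For a bounded set $A$, let $R(A)$ be the least $\theta$ such that $A$ lies in a translate of $\theta K$. This quantity is homogeneous, is subadditive under Minkowski sums, and is unchanged by taking convex hulls. Also $R([-x,x])\le2\|x\|_D$. If $Z=\sum\eps_jv_j$, then by Khintchine's inequality the ellipsoid $\DD=\{\sum c_jv_j:\sum c_j^2\le1\}$ lies in $\sqrt2\,\E[-Z,Z]$. Therefore
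\begin{equation}\label{ell}
h_\DD(f)\le\sqrt2\,\E|\langle f,Z\rangle|,\qquad R(\DD)\le3\,\E\|Z\|_D .
\end{equation}
The next lemma says that the points which make a finite set expensive can be detected by functionals with small signed sums.

\begin{lemma}\label{det}
Let $T$ be a symmetric convex body, $v_1,\dots,v_s\in\R^{2n}$ and $\theta>0$. The indices can be divided into ``cheap'' and ``detected'' ones so that:
\begin{enumerate}
\item[(i)] the cheap $v_j$ lie in $8T+\A'$, where $\A'$ is a symmetric convex subset of $8T+{\rm conv}\{\pm v_j\}$ with $R(\A')\le\theta$;
\item[(ii)] for the detected $j$ there are vectors $f_j$ with $\langle f_j,v_j\rangle=1$, $h_T(f_j)\le1/8$ and
$\sum_j|\langle f_j,x\rangle|\le 2s(1+\log s)\theta^{-1}\|x\|_D$ for all $x$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} The function $(y_j)\mapsto R(\{\pm y_j\})$ is a norm. If it is at most $\theta$ at some $(v_j-u_j)$ with $u_j\in8T$, all the indices are cheap. Otherwise the Hahn--Banach theorem gives $(g_j)$ in the dual unit ball with
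\[ \sum_j\big(\langle g_j,v_j\rangle-8h_T(g_j)\big)\ge\theta . \]
Testing on $y_j=\pm x$ shows that $\sum|\langle g_j,x\rangle|\le2\|x\|_D$. For some $m\ge1$, there are $m$ terms of the displayed sum which are at least $\theta/(m(1+\log s))$. Declare these indices detected, with $f_j=g_j/\langle g_j,v_j\rangle$. They contribute at most $2m(1+\log s)\theta^{-1}\|x\|_D$ to the sum in (ii). Now repeat with the remaining indices. $\hfill\square$

\medskip
We shall encode vectors so that a short list of candidates can be recovered even after much {\it non-negative} noise has been added. The construction combines locality-sensitive hashing \cite{IM} with the idea of superimposed codes \cite{KS}.

\begin{lemma}\label{hash}
Let $\CC$ be a bounded subset of a Euclidean space, $\rho>0$, $C\le s\le n^2$ and $k\ge Cs(1+w(\CC)^2/\rho^2)$. There is a smooth map $\varphi$ from the space to $[0,1]^k$ with
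\[ \|\varphi(v)\|_1\le Ck/s,\qquad\|\varphi(v)-\varphi(v')\|_1\le Ck|v-v'|/(s\rho), \]
and with the following property. Let $t\in\R_+^k$ and $\|t\|_1\le ck$. Consider those $v\in\CC$ for which there is a probability measure $\mu$ on $v+\rho B$ with $t_i\ge\int\varphi_i\,d\mu-\frac1{10}$ for all $i$. These $v$ are covered by $s$ balls of radius $C\rho\log^2n$ with centers in $\CC$.
\end{lemma}

\noindent{\bf Proof.} We may assume that $s=2^d$. Let ${\cal N}$ be a maximal $\rho$-separated subset of $\CC$. By Sudakov's inequality, $k/s$ exceeds a large multiple of $1+\log|{\cal N}|$.

Put $b=C\rho\log n$. Consider the random bit which equals $1$ when the fractional part of $\langle G,v\rangle/b+\xi$ is less than $1/2$, where $\xi$ is uniform in $[0,1]$. Let $H(v)$ be the product of $d$ independent such bits. Then ${\mathbb P}(H(v)=1)=1/s$ and ${\mathbb P}(H(v)\ne H(v'))\le4d|v-v'|/(sb)$. Call $v,v'$ {\it far} if $|v-v'|\ge b\log n$. In this case $\langle G,v-v'\rangle/b$ is within $1/n$ of uniform modulo $1$, so ${\mathbb P}(H(v)=H(v')=1)\le2/s^2$.

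Take $k$ independent copies of $H$, and put $I(v)=\{i:H_i(v)=1\}$. By Chernoff's bound and a union bound we can arrange that, for points of ${\cal N}$,
\[ |I(v)|\le\frac{2k}s,\qquad|I(v)\triangle I(v')|\le\frac{k|v-v'|}{1000\,s\rho},\qquad\Big|\bigcup_{l\le j}I(v_l)\Big|\ge\frac{0.9\,jk}s , \]
the last for any $j\le s/100$ pairwise far points.

The map $v\mapsto1_{I(v)}\in\ell_2^k$ has Lipschitz constant at most $\rho^{-1}\sqrt{k/(1000s)}$ on ${\cal N}$. Extend it by Kirszbraun's theorem, and project onto the convex set $\{\psi\in[0,1]^k:|\psi|^2\le2k/s\}$. Then square the coordinates and mollify at scale $\rho$. The resulting map $\varphi$ obeys the two bounds.

If $v$ is as in the statement and $v_0\in{\cal N}$ is within $\rho$ of $v$, then $\int\varphi_i\,d\mu\ge1/4$ for all but $0.04k/s$ of the indices in $I(v_0)$. Thus $j=\lfloor s/100\rfloor$ pairwise far points $v_0$ of this kind would give $0.86jk/s$ indices with $t_i\ge1/10$. This contradicts $\|t\|_1\le ck$. $\hfill\square$

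\medskip
The last lemma stores a vector of parameters as a translation, from which it can be read with very high precision.

\begin{lemma}\label{mem}
Let $Y\subset\R^{2n}$ be a subspace of dimension at least $cn$. Let $N',\W\subset Y$ be compact symmetric convex sets with $\E\|G_Y\|_{N'}\lesssim\sqrt n$ and $w(\W)\le n^{0.49}$, where $G_Y$ is standard Gaussian in $Y$. Let $k\le n^{0.9}$ and $e^{-\log^4n}\le\eta\le1$, and let $\beta:[0,1]^k\to Y$ be $n^C$-Lipschitz. There are a smooth $(n^C/\eta)$-Lipschitz map $\gamma:[0,1]^k\to\Lambda N'$ and a smooth map $\hat t:Y\to[0,1]^k$ such that
\[ |\hat t(y)-t|_\infty\le\eta,\quad\|d\hat t(y)\|\le n^2\eta\quad\mbox{whenever}\quad{\rm dist}(y,\gamma(t)+\beta(t)+\W)\le1/n . \]
\end{lemma}

\noindent{\bf Proof.} Take the standard triangulation of a grid of mesh about $\eta/8$. It has $e^{o(n)}$ vertices. Attach to them independent copies $G_\alpha$ of $G_Y$, and put $\gamma_0(t)=\delta\sum\lambda_\alpha(t)G_\alpha/|\lambda(t)|$, where $\lambda$ is the vector of barycentric coordinates. Each $\gamma_0(t)$ is distributed as $\delta G_Y$, and two values are independent when $|t-t'|_\infty\ge\eta/2$.

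For $\xi=\sqrt2\,\delta G_Y$ and any fixed $y\in Y$,
\[ \E\,{\rm dist}(\xi+y,2\W)\ge\E\,\frac{\langle\xi+y,\xi\rangle-2h_\W(\xi)}{|\xi|}\ge20r_0 \]
for a constant $r_0>0$. Also $\gamma_0(t)\in\Lambda N'$ with probability at least $1/2$. Both distances deviate by $r_0$ with probability at most $e^{-cn}$, and $\max|G_\alpha|\le n$ with probability near $1$. A union bound over a sufficiently fine net, of cardinality $e^{o(n)}$, therefore gives a realization with two properties. Every $\gamma_0(t)$ is within $2r_0$ of $\Lambda N'$, and the sets $\gamma_0(t)+\beta(t)+\W$ are $10r_0$ apart whenever their parameters are $\eta$ apart.

Let $\gamma$ be a slight mollification of $\pi_{\Lambda N'}\circ\gamma_0$. To each $y$ assign, measurably, some $t$ with ${\rm dist}(y,\gamma(t)+\beta(t)+\W)<2r_0$, or $0$ if there is none. Mollifying this assignment at scale $r_0$ gives $\hat t$. $\hfill\square$

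\section{Proof of the Main Theorem}\label{sec4}

Put $L=n^\eps$ and $a=L^{-10}n^{-5/11}$. We shall embed a ball of radius $c\sqrt a$ into $\Lambda L^3K$. The construction runs through the {\it levels} $\rho=\sqrt a,\sqrt a/L,\sqrt a/L^2,\dots$, the last of which lies in $[\delta,L\delta)$. Set
\[ s_\rho=La\sqrt n/\rho,\qquad k_\rho=\lceil L^6an^{3/2}\rho\rceil,\qquad k'_\rho=\lceil L^6a^2k_\rho^2\rceil . \]
Substituting $\delta\le\rho\le\sqrt a$, one finds
\begin{equation}\label{par1}
1/a\le\sqrt n\le k_\rho\le n^{9/11},\qquad a^2k_\rho\le L^{-20}n^{-1/11},\qquad k'_\rho\le k_\rho,
\end{equation}
\begin{equation}\label{par2}
a\sqrt{s_\rho}\,k_\rho\le\sqrt n,\qquad ak'_\rho\le\rho\sqrt n .
\end{equation}
Each inequality in (\ref{par2}) produces the exponent $5/11$.

For every level we reserve boundedly many {\it main registers}, of dimension $k_\rho$, and {\it auxiliary registers}, of dimension $k'_\rho$. These are subspaces given by Lemma~\ref{sub}, one for each measurement made below. The total number of steps depends only on the parameters and is at most $C$, so a factor $\Lambda$ may be lost at each step.

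A register is {\it released} some time after it has been used. At any moment, $P$ denotes the projection onto the sum of the unreleased registers, $X=\ker P$, and $x$ is the $X$-component of a point. During level $\rho$ the rank of $P$ is at most $Ck_\rho$.

\medskip
\noindent{\bf The initial ball.} Let $D_0=D\cap X$. Its symplectic polar in $X$ is $E_0=(1-P)E$, and $aE_0\subset D_0$ by Lemma~\ref{sub}(b) and (\ref{par1}). The body $Q=(\sqrt aB\cap D_0)+aE_0\subset2D$ satisfies, inside $X$,
\[ aQ^\omega\subset(\sqrt aB+aE_0)\cap D_0\subset2Q . \]
By Lemma~\ref{sym}, a closed $2n$-ball of radius $c\sqrt a$ embeds into the product of $Q$ with the ellipsoids $S_F(\sqrt aB\cap F)$, where $F$ runs over the registers. We modify this embedding step by step, and $U$ always denotes its current image.

\medskip
\noindent{\bf Measurements.} Put $\W=n^{-1/25}B+La\sum(1-P')E$, where $P'$ runs over the projections onto all sums of registers. By (\ref{flat}), $w(\W)\le n^{0.49}$. To each register attach a complex {\it memory subspace} of dimension at least $cn$. We choose these inside the span of the last $\lfloor n/2\rfloor$ coordinates, orthogonal to each other and to all the registers. In each of them apply Lemma~\ref{mem} to the section of $N$ and the projection of $\W$, with $k$ the dimension of the register, $\beta=0$ and $\eta=e^{-\log^4n}$.

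Each measurement attaches to every point of $U$ an outcome $t$, and translates $x$ by the corresponding {\it code} $\gamma(t)\in\Lambda N$. The sequence $\tau$ of the outcomes obtained so far is the {\it label} of the point. Apart from the codes, $x$ will be the sum of boundedly many vectors, each of $D$-norm $\lesssim1$ and each lying in $\Lambda n^{-1/22}B$ or in some $a(1-P')E$. This will be visible at each step. Consequently, at all times
\begin{equation}\label{stand}
\|x\|_D\lesssim1,
\end{equation}
and the maps $\hat t$ combine to a smooth function $\hat\tau(x)$ for which $\hat\tau(x)-\tau$ and $d\hat\tau(x)$ are of size at most $n^Ce^{-\log^4n}$.

We now describe a measurement. It is the classical form of von Neumann's pointer coupling. Let $F$ be an unused register of dimension $k$. Let $g=(g_1,\dots,g_k)$ be smooth, non-negative and $n^C$-Lipschitz in $(z,\tau)$, where $z$ is either $x$ or the component in another register.

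First apply $S_F^{-1}$. Then, as in \cite{Tr,Sch}, embed each coordinate disc of $F$ into the strip $\{t_i>0,\ 0<\vartheta_i<1\}$, preserving area, so that a point $\zeta$ gets $t_i\le\pi|\zeta|^2+a/k$. Next apply the time-one flow of
\[ H=\sum_i\vartheta_i\,g_i(z,\hat\tau(x)), \]
with the sign convention $\dot t_i=g_i$. The $\vartheta_i$ are constant. The point $z$ moves with velocity $\pm J\sum\vartheta_i\nabla_zg_i$, and the dependence on $\hat\tau$ adds a negligible velocity to $x$. The final value of $t$ is the outcome. We shall always have $\sum g_i\le a$ along the flow, so that
\begin{equation}\label{out}
t_i\ge\int_0^1g_i,\qquad\sum t_i\le6a .
\end{equation}
Finally, regard the $\vartheta_i$ modulo $1$ and translate $x$ by $\gamma(t)$. This is achieved by the flow of $\pm\omega(\gamma(t),x)$, which preserves $t$ and changes, besides $x$, only the angles $\vartheta_i$. (Compare the lifting step of symplectic folding \cite{Sch}.) Return to $F$ by reading $(t_i,\vartheta_i)$ as action-angle coordinates, and apply $S_F$. The whole operation is a symplectic embedding of a neighborhood of $U$, and it leaves the $F$-component in $S_F(2\sqrt aB\cap F)$.

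\medskip
\noindent{\bf Two kinds of information.} Let $\sigma$ run over the cube of labels. A statement involving $\sigma$ holds {\it locally} if, for some $\eta\ge n^{-C}$ and every $\sigma$, it holds at all points of $U$ with $|\tau-\sigma|_\infty\le\eta$. By $\A_\sigma$ we denote a family of compact symmetric convex subsets of $n^CB$ with $R(\A_\sigma)\lesssim L^3$. The family may change from step to step, and need not be continuous in $\sigma$. We consider two properties of $U$.

\begin{enumerate}
\item[I$(\rho)$:] Locally $x\in\A_\sigma+\Lambda\rho B$.
\item[II$(\rho,s)$:] There is a set $\CC\ni0$ with $w(\CC)\lesssim L^2\rho^2\sqrt n$, there are sets $V_\sigma\subset\CC$ of at most $s+1$ points, and each point of $U$ carries a vector $v\in\CC$, such that locally
\[ x-v\in\A_\sigma+\Lambda\rho B,\qquad v\in V_\sigma+\Lambda\rho B . \]
\end{enumerate}

Given a local statement, we take a smooth product partition of unity $\chi_\alpha$ on the cube of labels. It is indexed by the points $\alpha$ of a grid, $\chi_\alpha$ is supported within $\eta/2$ of $\alpha$, and $\sum|\nabla\chi_\alpha|\le n^C$. We write $\A(\tau)=\sum\chi_\alpha(\tau)\A_\alpha$, and likewise for other families. Such averages satisfy the same bound on $R$ and are $n^C$-Lipschitz in the Hausdorff metric. Hence an inclusion in $\A(\tau)$, with $\tau$ the label of the point, gives a local inclusion in $\A(\sigma)+N$. Codes and negligible errors lie in $\Lambda N$, and are absorbed into $\A_\sigma$.

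\begin{lemma}\label{list}
Suppose that $\rho=\sqrt a$ and $U$ is the initial ball, or that I$(L\rho)$ holds. Then one measurement in a main register of level $\rho$ produces II$(\rho,s_\rho)$.
\end{lemma}

\noindent{\bf Proof.} In the first case let $\CC=aE_0$ and $v(x,\tau)=\pi_\CC x$, so that $|x-v|\le\rho$ on $U$. In the second case let
\[ u=x-\pi_{\A(\tau)}x,\qquad v(x,\tau)=u-\pi_Nu . \]
On $U$ we have $|u|\le r:=\Lambda L\rho$, and $h_N(v)=\langle v,\pi_Nu\rangle\le r^2$. So $v$ lies in $\CC=rB\cap r^2N^\circ$, while $x-v\in\A(\tau)+N$. In both cases $w(\CC)\lesssim L^2\rho^2\sqrt n$. Moreover $v$ is $1$-Lipschitz in $x$ and, for $|x|\le n^C$, it is $\frac12$-H\"older in $\tau$ with constant $n^C$.

Lemma~\ref{hash} applies with $s=s_\rho$ and $k=k_\rho$. Put $h=C_1a/k$ with $C_1$ large, and measure $g=h\varphi(v(x,\tau))$, mollified at a sufficiently small scale $n^{-C}$. Then $\sum g_i\le Ca/s\le a$, and the speed of $x$ is at most
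\[ Ca/(s\rho)=C\delta/L . \]
Thus $x$ moves by a vector of $N$.

Let the point carry the initial value of $v$. By (\ref{out}), $t/h$ has $\ell_1$-norm at most $6k/C_1$ and dominates an average of $\varphi$ over $v+\rho B$. Applying Lemma~\ref{hash} to the last block of $\sigma$, divided by $h$, gives the list $V_\sigma$. $\hfill\square$

\medskip
A main register is too large to be released as it is. We first have to measure its own contents.

\begin{lemma}\label{rel}
After a measurement in a main register $F$ of level $\rho$, one can make boundedly many measurements in auxiliary registers of that level, and then release all these registers together with $F$, preserving II$(\rho,s)$.
\end{lemma}

\noindent{\bf Proof.} Let $k=k_\rho$ and $k'=k'_\rho$. Let $y$ be the $F$-component, $z=S_F^{-1}y$ and $N_F=S_F^{-1}(N\cap F)$. By Lemma~\ref{sub}(a),(c) and (\ref{par1}) we have $w(N_F^\circ)\lesssim\lambda:=\sqrt a\,k$, the polar being taken in $F$. Suppose that locally
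\[ z\in S_F^{-1}\A_\sigma+\Lambda rB,\qquad\A_\sigma\subset F . \]
At the start this holds with $r=\sqrt a$.

If $r>1/\lambda$, repeat the second case of the proof of Lemma~\ref{list} in the variable $z$. Use $N_F$ in place of $N$, the precision $r/L$, and the list size $s=L^3a/r^2$. Lemma~\ref{hash} requires a dimension $\lesssim sL^2r^2\lambda^2=L^5a^2k^2$, so an auxiliary register suffices. The speed of $z$ is at most $CaL/(sr)=Cr/L^2$. We obtain a list of $s$ vectors $v_j\in F$ of length $\lesssim r$. By (\ref{ell}) and Lemma~\ref{sub}(c),
\[ R(\{\pm S_Fv_j\})\lesssim r\sqrt s/\sqrt a=L^{3/2}. \]
So the whole list can be absorbed into $\A_\sigma$, and our supposition now holds with $r/L$.

After boundedly many steps $r\le1/\lambda$, and then $rB\cap F\subset\Lambda N_F$. Thus locally $y\in\A_\sigma$. Throughout, $|z|\le C\sqrt a$, and $x$ has changed only by codes and negligible vectors.

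The component $y'$ in each of the auxiliary registers has length $\lesssim\sqrt a+a\sqrt{k'}$. By Lemma~\ref{sub}(a) and (\ref{par2}),
\[ y'\in\Lambda N+\Lambda\delta(1+ak')B\subset\Lambda N+\Lambda\rho B . \]
Hence adding $y$ and all the $y'$ to $x$ preserves II$(\rho,s)$. By Lemma~\ref{sub}(c) and (\ref{par1}), these vectors have $D$-norm $\lesssim1$ and length $\lesssim n^{-1/22}$, as required for (\ref{stand}). $\hfill\square$

\medskip
The lists of Lemma~\ref{list} may be too long to fit into a translate of $L^3K$. The following lemma, which is the heart of the proof, shortens them.

\begin{lemma}\label{prune}
Suppose that II$(\rho,s)$ holds with $s\le s_\rho$. If $s\le L^2$, then I$(\rho)$ holds. Otherwise one measurement in a main register of level $\rho$ produces II$(\rho,s/L)$.
\end{lemma}

\noindent{\bf Proof.} Let $\rho'=\Lambda\rho\ge\rho$ be the radius appearing in II$(\rho,s)$. Apply Lemma~\ref{det} to $V_\sigma=\{v_{\sigma j}\}$, with $T_\sigma=\A_\sigma+N+2\rho'B$ and $\theta=L^3$. We get sets $\A'_\sigma$ and functionals $f_{\sigma j}\in N^\circ$ with
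\begin{equation}\label{W}
\sum_j|\langle f_{\sigma j},x\rangle|\le W\|x\|_D,\qquad W\lesssim s/L^3 .
\end{equation}
For a point of $U$ with label near $\sigma$, choose $j(\sigma)$ with $|v-v_{\sigma j(\sigma)}|\le\rho'$. Then $x\in v_{\sigma j(\sigma)}+T_\sigma$. If $j(\sigma)$ is detected, it follows that
\begin{equation}\label{on}
\langle f_{\sigma j(\sigma)},x\rangle\ge7/8 .
\end{equation}
When $s\le L^2$ this contradicts (\ref{stand}) and (\ref{W}). So $j(\sigma)$ is always cheap and $x\in9T_\sigma+\A'_\sigma$, which is I$(\rho)$.

Now let $s'=s/L>L$ and $k=k_\rho$. Take $\varphi$ from Lemma~\ref{hash} for $\CC,\rho',s',k$, and let $h=C_1a/k$. Fix a smooth $\psi:\R\to[0,1]$ which equals $0$ below $1/4$ and $1$ above $1/2$. With $C_2$ a large constant, define
\[ \DD_\alpha=\Big\{\sum_jc_j(1-P)Jf_{\alpha j}:\ \sum_jc_j^2\le C_2^2a^2/s'\Big\},\qquad e_{\alpha j}(\tau)=h_{\DD(\tau)}(f_{\alpha j}). \]
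Here and below $j$ runs over the detected indices. We measure
\[ g(x,\tau)=2h\sum_\alpha\chi_\alpha(\tau)\sum_j\Big[\psi(\langle f_{\alpha j},x\rangle)+4e_{\alpha j}(\tau)\Big]\varphi(v_{\alpha j}). \]

{\it The motion of $x$.} Up to a negligible error, the velocity of $x$ is an average, with weights $\chi_\alpha(\tau)$, of vectors $\sum_jc_j(1-P)Jf_{\alpha j}$ with $|c_j|\le C_2a/s'$. By (\ref{W}) these vectors lie in $a(1-P)E\subset D$, so (\ref{stand}) persists along the flow. Moreover, $c_j\ne0$ only if $\langle f_{\alpha j},x\rangle>1/4$, and by (\ref{W}) this happens for at most $\Lambda W\le s'$ indices. Therefore the displacement of $x$ lies at all times in $\DD(\tau)$, up to a negligible error.

Let $Z_\alpha=C_2a(s')^{-1/2}\sum_j\eps_j(1-P)Jf_{\alpha j}$. By (\ref{W}) and (\ref{norm}), $J\sum_j\eps_jf_{\alpha j}\in WE\subset WD$. Together with Lemma~\ref{sub}(d), (\ref{par1}) and (\ref{par2}), this gives
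\[ \E\|Z_\alpha\|_D\lesssim\frac a{\sqrt{s'}}\Big(W+\sqrt{sk}+\frac{Wk}{\sqrt n}\Big)\lesssim a\sqrt{Lk}+\frac{a\sqrt s\,k}{\sqrt n}\lesssim1 . \]
By (\ref{ell}) and (\ref{W}) we conclude that $R(\DD(\tau))\lesssim1$, and that $\sum_je_{\alpha j}(\tau)\lesssim W$ for every $\alpha$. The first bound lets us absorb the displacement into $\A_\sigma$. The second, with the count of indices above, gives $\sum g_i\le\Lambda aW/s'\le a$.

{\it The new list.} Suppose that $\chi_\alpha(\tau)>0$ and that $j=j(\alpha)$ is detected. Then the corresponding square bracket in $g$ is at least $1$ throughout the flow. This is clear when $e_{\alpha j}\ge1/4$. Otherwise, by (\ref{on}), $\langle f_{\alpha j},x\rangle$ is at least $5/8$ up to a negligible error, and $\psi=1$.

If such $\alpha$ have total weight at least $1/2$, then (\ref{out}) shows that $t/h$ dominates, up to a negligible error, an average of $\varphi$ over $v+\rho'B$. By Lemma~\ref{hash}, $v$ then lies locally within $\Lambda\rho$ of a list of $s'$ points.

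If not, the $\alpha$ with $j(\alpha)$ cheap have weight at least $1/2$. For each of them $v\in9T_\alpha+\A'_\alpha$, and so $v\in18T(\tau)+2\A'(\tau)$. For these points of $U$ we absorb $v$ into $\A_\sigma+\Lambda\rho B$ and let them carry the vector $0$ instead. Adding $0$ to the list, we obtain II$(\rho,s')$. $\hfill\square$

\medskip
It remains to translate the pieces into place. Some care is needed, because the memory subspaces must be translated as well, and because the numbers $M_j$ are not bounded in terms of $n$.

\begin{lemma}\label{move}
Suppose that all the registers have been released and that locally $x\in\A_\sigma$. Then $U$ embeds symplectically into $\Lambda L^3K$.
\end{lemma}

\noindent{\bf Proof.} Let $\theta\lesssim L^3$ bound all the $R(\A_\alpha)$, and choose $b_\alpha$ with $\A_\alpha+b_\alpha\subset\theta K$. Since $0\in\A_\alpha$, we have $b_\alpha\in\theta K$. Let $T$ be the projection of $K$ to the first complex coordinate, and let $z_0$ be its centroid. Then $3z_0-T\subset2T$. So, adding to $b_\alpha$ an element of $2\theta K$ and tripling $\theta$, we may assume that all the $b_\alpha$ have the same first coordinate. Put $b(\tau)=\sum\chi_\alpha(\tau)b_\alpha$. Then $x+b(\tau)\in\theta K$ on $U$, and $M^{-1}b$ is $n^C$-Lipschitz.

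Let $Y$ be the span of the coordinates $2,\dots,\lceil n/2\rceil$, and $Y'$ the span of the later ones. Subscripts $Y,Y'$ denote projections. Since the codes lie in $Y'$, we have $x_Y\in\W_Y$. Apply Lemma~\ref{mem} on the whole cube of labels, with the sets $M^{-1}(K\cap-K)\cap Y$ and $M^{-1}\W_Y$, with $\beta=M^{-1}b_Y$, and with $\eta=e^{-\log^2n}$. Call the resulting maps $\gamma_*$ and $\hat\tau_*$. The map $\phi=\gamma_*+\beta$ is bounded by $n^3$ and is $e^{2\log^2n}$-Lipschitz.

{\it Step 1: translating $x_Y$ by $M\phi(\tau)$.} A complex coordinate $x_j$ of $Y$ with $M_j\le e^{\log^3n}$ is translated by the flow of $\pm\omega(M_j\phi_j(\hat\tau(x)),x_j)$. Since $\hat\tau$ has precision $n^Ce^{-\log^4n}$, both the error and the motion of $x_{Y'}$ are negligible.

Call the other coordinates of $Y$, together with the first coordinate, {\it waiting}. As long as at least two coordinates are waiting, choose half of them (rounded down, and not the first) as targets, and give each target its own partner among the rest. Suppose that all the waiting coordinates lie in a disc of area $A$; initially $A=n^3$.

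Fix a real coordinate of a target, and let $\phi_0$ be the corresponding component of $\phi$. As in a measurement, embed the disc of the partner into $\{0<t<2A,\ 0<\vartheta<1\}$, and increase $t$ by $An^{20}(\phi_0(\hat\tau(x))+n^3)$. Now $t/(An^{20})-n^3$ equals $\phi_0(\tau)$ up to $3n^{-20}$. Translate the chosen real coordinate by $M_j$ times this function of $t$. Besides that coordinate, this changes only $\vartheta$, which we regard modulo $1$. Return the partner to a disc by action-angle coordinates, and treat the other real coordinate in the same way.

Such a round multiplies $A$ by at most $n^C$, and there are at most $C\log n$ rounds. Hence always $A\le e^{C\log^2n}$. It follows that $x_{Y'}$ moves negligibly, and that the changes suffered by a coordinate while it is waiting are negligible multiples of its $M_j$. At the end $x_Y$ has been translated by $M\phi(\tau)$, up to an error in $n^{-5}MB$.

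{\it Step 2: the other coordinates.} The label can now be read as $\hat\tau_*(M^{-1}x_Y)$. Apply the flow of
\[ \pm\omega\big(b_{Y'}(\hat\tau_*(M^{-1}x_Y)),\,x_{Y'}\big). \]
Let $M_0$ be the least $M_j$ in $Y$. Both arguments of $\omega$ have length at most $n^CM_0$. So the coordinate $x_j$ of $Y$ moves with speed at most $n^Ce^{-\log^2n}M_0^2/M_j$, which is a negligible multiple of $M_j$. The reading therefore stays valid, and $x_{Y'}$ is translated by $b_{Y'}(\tau)$, up to a negligible multiple of $MB$. Finally, translate the first coordinate by the constant first coordinate of $b$.

Altogether $x$ is sent into $x+b(\tau)+M\gamma_*(\tau)+n^{-4}MB$. By (\ref{flat}), this set lies in $(\theta+\Lambda)K$. $\hfill\square$

\medskip
We can now put the steps together.

\noindent{\bf Proof of Theorem \ref{main}.} By Viterbo's bound we may assume that $n$ is large. Start with the initial ball. At each level $\rho$, apply Lemma~\ref{list} and then Lemma~\ref{prune} repeatedly, following every measurement in a main register by Lemma~\ref{rel}. Since $s_\rho\le n$, we reach I$(\rho)$ after at most $1/\eps$ repetitions, and we pass to the next level.

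After the last level all the registers have been released, and locally $x\in\A_\sigma+\Lambda L\delta B$. By (\ref{flat}) the second summand lies in $\Lambda LN$, so it can be absorbed into $\A_\sigma$. Lemma~\ref{move} now embeds a ball of radius $c\sqrt a$ into $\Lambda L^3K$. Together with (\ref{norm}) this gives
\[ \frac{c^Z(K)}{c_B(K)}\lesssim\frac{L^6}a=n^{5/11+16\eps}. \]
As $\eps$ was arbitrarily small, the theorem follows. $\hfill\square$

\end{document}
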